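\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\avg}{avg}

\title[Uniform estimates of arbitrary rank]{Uniform estimates of arbitrary rank for multi-linear singular integrals along commuting flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Muscalu, Tao and Thiele proved $L^p$ estimates for $n$-linear multiplier forms singular along a line, uniformly as the line degenerates, and left open the case of a singular subspace of dimension $k>1$. We prove uniform estimates for every $k<n/2$ and all H\"older exponents $1<p_i<\infty$, for multipliers invariant along the subspace. For $k\ge2$ we show that this invariance cannot be dropped. The estimates follow from a theorem on arbitrary commuting flows: a Calder\'on--Zygmund kernel carried by a subspace of $\R^n$ which makes an angle less than $\pi/4$ with every coordinate axis defines a bounded $n$-linear operator, even after maximal truncation and maximal modulation.
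\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma:=\{\xi\in\R^n:\xi_1+\dots+\xi_n=0\}$. A bounded function $m$ on $\Gamma$ defines a form on Schwartz functions on the line,
$$\Lambda_m(f_1,\dots,f_n):=\int\delta(\xi_1+\dots+\xi_n)\,m(\xi)\prod_{i=1}^n\hat f_i(\xi_i)\,d\xi .$$
The estimates of interest are
\begin{equation}\label{form}
|\Lambda_m(f_1,\dots,f_n)|\le C\prod_{i=1}^n\|f_i\|_{p_i},\qquad 1<p_i<\infty,\quad \sum_{i=1}^n\frac1{p_i}=1 .
\end{equation}
Call a $k$-dimensional subspace of $\R^n$ \emph{non-degenerate} if any $k$ of the coordinate functions are linearly independent on it. Extending the work of Lacey and Thiele \cite{LT1,LT2} on the bilinear Hilbert transform, Muscalu, Tao and Thiele \cite{MTT1} proved \eqref{form} for Mikhlin symbols relative to a non-degenerate subspace $\Gamma'\subset\Gamma$ of dimension $k<n/2$. Their constant deteriorates as $\Gamma'$ degenerates.

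In \cite{MTT2} the same authors removed this dependence when $k=1$ and all $p_i>2$. If $v$ spans $\Gamma'$, they formulate the symbol estimates in the metric $d_v(\xi,\xi')=\max_i|\xi_i-\xi_i'|/|v_i|$ and obtain a constant independent of $v$. They left the case $k>1$ open, for want of an analogue of $d_v$.

We propose the following analogue. For $w\in(0,\infty)^n$ let $L_w$ be the diagonal matrix with entries $w_i$, and put
$$|\xi|_w:=|L_w^{-1}\xi|,\qquad d_w(\xi,\Gamma'):=\inf_{\gamma\in\Gamma'}|\xi-\gamma|_w .$$
Let $c\in(0,1)^n$ with $\sum c_i=k$. We call $w$ \emph{$c$-balanced} for $\Gamma'$ if the orthogonal projection onto $L_w^{-1}\Gamma'$ has diagonal entries $c_1,\dots,c_n$. This is the radial isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}. Every non-degenerate $\Gamma'$ has a $c$-balanced weight, unique up to a scalar (Lemma \ref{weights}). For $k=1$ it is $w_i=|v_i|/\sqrt{c_i}$, so that $d_w$ is comparable to $d_v$. Throughout we put $N:=20n$.

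\begin{theorem}\label{uniform}
Let $1\le k<n/2$ and let $p_1,\dots,p_n$ be as in \eqref{form}. Fix $c$ with $\sum c_i=k$ and $0<c_i<\min(\frac12,1-\frac1{p_i})$. Let $\Gamma'\subset\Gamma$ be a non-degenerate subspace of dimension $k$, with $c$-balanced weight $w$. Suppose that $m$ is invariant under translations by $\Gamma'$, and that
\begin{equation}\label{symbol}
|\partial_{u_1}\cdots\partial_{u_s}m(\xi)|\le d_w(\xi,\Gamma')^{-s}\,|u_1|_w\cdots|u_s|_w
\end{equation}
for all $0\le s\le N$, $u_1,\dots,u_s\in\Gamma$ and $\xi\in\Gamma\setminus\Gamma'$. Then \eqref{form} holds with a constant depending only on $n$, $c$ and the $p_i$.
\end{theorem}

A suitable $c$ always exists: at most one $p_i$ is below $2$, so $\sum_i\min(\frac12,1-\frac1{p_i})>\frac{n-1}2\ge k$. The choice $c_i=k/n$ serves for all $p_i>n/(n-k)$.

The invariance of $m$ says that $\Lambda_m$ itself has a $k$-dimensional group of modulation symmetries. It is not assumed in \cite{MTT2}, but in higher rank it cannot be omitted.

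\begin{proposition}\label{counter}
Let $2\le k<n/2$. Without the invariance hypothesis, Theorem \ref{uniform} is false for every choice of $c$ and of the exponents.
\end{proposition}

Theorem \ref{uniform} is a special case of our main result, in which the $n$ functions are moved by unrelated commuting flows. A \emph{Calder\'on--Zygmund kernel} on a Euclidean space $V$ is a tempered distribution $K$ whose Fourier transform is a function with $|\partial^\alpha\hat K(\eta)|\le|\eta|^{-|\alpha|}$ for $|\alpha|\le N$. Such a $K$ agrees with a function away from the origin. Let $U_1^t,\dots,U_n^t$ be commuting, jointly measurable, measure preserving flows on a $\sigma$-finite space $X$. For a subspace $V\subset\R^n$ and a Calder\'on--Zygmund kernel $K$ on $V$, define
$$T^*(F)(x):=\sup_{0<\epsilon<R}\ \sup_{\theta\in\R^n}\Big|\int_{t\in V,\ \epsilon<|t|<R}\ \prod_{i=1}^nF_i(U_i^{t_i}x)\,e^{-2\pi i\theta\cdot t}K(t)\,dt\Big| .$$

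\begin{theorem}\label{main}
Let $1<p_i<\infty$, $\frac1p=\sum\frac1{p_i}$ and $0\le c_i<\min(\frac12,1-\frac1{p_i})$. Suppose that
\begin{equation}\label{angle}
\dist(e_i,V)^2\le c_i\qquad(1\le i\le n),
\end{equation}
where $e_1,\dots,e_n$ is the standard basis. Then
$$\|T^*(F)\|_p\le C\prod_{i=1}^n\|F_i\|_{p_i},$$
where $C$ depends only on $n$, $c$ and the $p_i$.
\end{theorem}

The constant is uniform in the subspace, the kernel and the flows, and $p<1$ is allowed. Theorem \ref{uniform} comes from the flows $x\mapsto x+t/w_i$ on the line, so that the degeneration of $\Gamma'$ is absorbed in the speeds of the flows. The \emph{coordinate flows} $x\mapsto x+te_i$ on $\R^n$ give the following.

\begin{corollary}\label{simplex}
Let $n/2<d\le n$. Let $\beta_1,\dots,\beta_n\in\R^d$ be vectors any $d$ of which are linearly independent, and let $K$ be a Calder\'on--Zygmund kernel on $\R^d$. Then
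$$\sup_{0<\epsilon<R}\ \sup_{\theta\in\R^d}\Big|\int_{\epsilon<|t|<R}\ \prod_{i=1}^nF_i\big(x+(\beta_i\cdot t)e_i\big)\,e^{-2\pi i\theta\cdot t}K(t)\,dt\Big|$$
is bounded from $L^{p_1}(\R^n)\times\dots\times L^{p_n}(\R^n)$ to $L^p(\R^n)$ whenever $1<p_i<\infty$, $\frac1p=\sum\frac1{p_i}$ and $\sum_i\min(\frac12,1-\frac1{p_i})>n-d$. The last condition holds whenever $p\ge1$.
\end{corollary}

For $n=3$ and $k=1$, Theorem \ref{uniform} contains the uniform bounds for the bilinear Hilbert transform in the open Banach range. These are due to Uraltsev and Warchalski \cite{UW}, following Thiele \cite{Thiele}, Grafakos and Li \cite{GL} and Li \cite{Li}. Fraccaroli, Saari and Thiele \cite{FST2} proved uniform bilinear bounds in higher dimensions, and Vandanjon \cite{Van} treated certain fixed degenerate subspaces of higher rank. We know of no earlier analogue of the theorem of \cite{MTT2} with $k\ge2$. For translations on the line and $V=\R^n$, Theorem \ref{main} is essentially the multi-linear Carleson--Hunt theorem of Li and Muscalu \cite{LM}.

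The operators in Corollary \ref{simplex} lie between two much studied singular Brascamp--Lieb integrals; see the survey \cite{DT}. With $d=n$ and $\theta=0$ one has the twisted paraproduct. Bounds in restricted ranges are due to Kova\v c \cite{Kovac} for $n=2$ and to Durcik, Fraccaroli and Roos \cite{DFR} for $n=3$; see also \cite{DR}. With $d=1$ and $\theta=0$ one has the simplex Hilbert transform. Its case $n=2$, the triangular Hilbert transform, is bounded at the symmetric exponents by the recent preprint \cite{OAI}. We know of no earlier bound for any of the intermediate operators with $1<d<n$, the simplest of which is
$$\mathrm{p.v.}\iint F_1(x+se_1)\,F_2(x+te_2)\,F_3(x+(s+t)e_3)\,K(s,t)\,ds\,dt .$$
Since $\sum_i\dist(e_i,V)^2=n-\dim V$, our hypothesis forces $\dim V>n/2$. The triangular Hilbert transform has angle exactly $\pi/4$, and we prove nothing at or beyond that threshold.

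Time-frequency arguments normally localize all the functions to a common spatial interval, and for unrelated flows no such interval exists. We therefore select trees for each function separately, along the orbits of its own flow, and combine them one point at a time. The selected trees are sorted into layers with disjoint spatial supports. A phase plane projection, in the spirit of \cite{MTT2,FST1}, moves a whole layer to frequency zero. The interaction of $n$ layers is then a twisted paraproduct. We show that it has moments of every order, so that the supremum over all choices of layers costs only an arbitrarily small power of their number.

Trees are counted with the variational Carleson theorem, which we quote in the following form.

\begin{theorem}[\cite{OSTTW}]\label{varcar}
Let $r>2$, and put
$$\V_rf(x):=\sup_{\xi_0<\xi_1<\dots}\Big(\sum_\nu\Big|\int_{\xi_{\nu-1}}^{\xi_\nu}\hat f(\eta)e^{2\pi ix\eta}\,d\eta\Big|^r\Big)^{1/r}.$$
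Then $\|\V_rf\|_p\le C_{p,r}\|f\|_p$ for $r'<p<\infty$.
\end{theorem}

We write $\la y\ra:=1+|y|$, and $\pi_W$ for the orthogonal projection onto $W$. The Fourier multiplier with symbol $\varphi$ is $\varphi(D)$, and $M$ is the Hardy--Littlewood maximal operator. We fix a smooth even function $\phi$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$, and set $P_j:=\phi(2^{-j}D)$ and $Q_j:=P_j-P_{j-1}$.

\section{Balanced weights and first reductions}

Let $W\subset\R^n$ have dimension $k$, and let $O$ be an $n\times k$ matrix whose columns are an orthonormal basis of $W$. For a $k$-element set $B\subset\{1,\dots,n\}$, let $O_B$ consist of the rows indexed by $B$, and put $\rho_W(B):=(\det O_B)^2$. The Cauchy--Binet formula, applied to $O$ and to $O$ with row $i$ deleted, gives
\begin{equation}\label{binet}
\sum_B\rho_W(B)=1,\qquad\sum_{B\ni i}\rho_W(B)=|\pi_We_i|^2 .
\end{equation}

\begin{lemma}[cf.\ \cite{Barthe,Forster}]\label{weights}
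Let $W$ be non-degenerate, $1\le k<n$, and let $c\in(0,1)^n$ with $\sum c_i=k$. Then $W$ has a $c$-balanced weight $w$, unique up to a scalar. The ratio $\max w_i/\min w_i$ is bounded in terms of $c$ and a lower bound for $\min_B\rho_W(B)$.
\end{lemma}

\begin{proof}
Write $w_i=e^{-y_i/2}$. Then $\rho_{L_w^{-1}W}(B)$ is proportional to $\rho_W(B)e^{y\cdot\one_B}$. By \eqref{binet}, $w$ is $c$-balanced exactly when $y$ is a critical point of
$$\Phi(y):=\log\sum_B\rho_W(B)e^{y\cdot\one_B}-c\cdot y .$$
This function is constant along $(1,\dots,1)$ and strictly convex modulo that direction. The point $c$ lies in the relative interior of the convex hull of the $\one_B$. Hence
$$\Phi(y)\ge\log\min_B\rho_W(B)+\kappa\,(\max y_i-\min y_i)$$
with $\kappa=\kappa(c)>0$. Since $\Phi(0)=0$, all the claims follow.
\end{proof}

The hypothesis \eqref{angle} is used through the next two lemmas.

\begin{lemma}\label{bases}
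Suppose that $|\pi_We_i|^2\le c_i<c_i'$ for all $i$. There are a constant $A\ge16$, depending only on $n,c,c'$, and a non-empty family $\mathcal B$ of $k$-element sets, such that
\begin{align}
16|\gamma|&\le A\max_{i\in B}|\gamma_i|&&(\gamma\in W,\ B\in\mathcal B),\label{graph}\\
\min_{B\in\mathcal B}\prod_{i\in B}N_i&\le\prod_{i=1}^nN_i^{c_i'}&&(N_1,\dots,N_n\ge1).\label{mean}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal B:=\{B:\rho_W(B)\ge\kappa^2\}$. All singular values of $O_B$ are at most $1$, so for $B\in\mathcal B$ they are at least $\kappa$. This gives \eqref{graph} with $A=16\sqrt n/\kappa$. Condition the probability $\rho_W$ on $\mathcal B$. By \eqref{binet} the event $i\in B$ then has probability at most $c_i/(1-2^n\kappa^2)$, which is at most $c_i'$ for small $\kappa$. A minimum is at most a geometric mean, and \eqref{mean} follows.
\end{proof}

\begin{lemma}\label{maximal}
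Under the hypotheses of Theorem \ref{main}, with $d=\dim V$, the operator
$$\mathcal M(F)(x):=\sup_{R>0}R^{-d}\int_{t\in V,\ |t|<R}\ \prod_{i=1}^n|F_i(x+t_ie_i)|\,dt$$
is bounded from $\prod L^{p_i}(\R^n)$ to $L^p(\R^n)$, uniformly in $V$.
\end{lemma}

\begin{proof}
Put $b_i:=|\pi_Ve_i|^2$ and $u_i:=\pi_Ve_i/\sqrt{b_i}$, so that $\sum b_i\,u_i\otimes u_i$ is the identity on $V$ and $\sum b_i=d$. Ball's form of the Brascamp--Lieb inequality \cite{Ball} states that
$$\int_V\prod g_i(t\cdot u_i)^{b_i}\,dt\le\prod\Big(\int g_i\Big)^{b_i}\qquad(g_i\ge0).$$
It gives $\mathcal M(F)\le2^d\prod M_i(|F_i|^{1/b_i})^{b_i}$, where $M_i$ is the maximal operator in the variable $x_i$. Finally $p_ib_i\ge p_i(1-c_i)>1$.
\end{proof}

Define $K_j$ by $\hat K_j(\eta):=\hat K(\eta)\phi(2^{-j}|\eta|)$. We recall the standard estimate
\begin{equation}\label{cotlar}
|K_j(t)-K(t)\one_{|t|>\epsilon}|\le C2^{jd}\la2^jt\ra^{-d-1}\qquad(2^{-j-1}<\epsilon\le2^{-j}).
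\end{equation}

\begin{proof}[Theorem \ref{main} implies Theorem \ref{uniform}]
Let $V:=(L_w^{-1}\Gamma')^\perp$, so that \eqref{angle} holds with equality. By \eqref{symbol}, $m\circ L_w$ is a Mikhlin symbol on the hyperplane $V\cap L_w^{-1}\Gamma$ of $V$. Extend it to $V$ by
$$\tilde m(\eta'+\eta''):=m(L_w\eta')\,\phi(|\eta''|/|\eta'|),$$
where $\eta'$ is in that hyperplane and $\eta''$ is orthogonal to it. Up to a constant depending on $n$, we have $\tilde m(\eta)=\hat K(-\eta)$ for a Calder\'on--Zygmund kernel $K$ on $V$. Put
$$Tf(x):=\Big\la K,\prod_if_i(x+t_i/w_i)\Big\ra=\int_{\R^n}\tilde m(\pi_VL_w^{-1}\xi)\prod_i\hat f_i(\xi_i)e^{2\pi ix\xi_i}\,d\xi .$$
Letting $j\to\infty$ in \eqref{cotlar} gives $|Tf|\le CT^*(f)+C\prod|f_i|$ for the flows $x\mapsto x+t/w_i$. Hence $\|Tf\|_1\le C\prod\|f_i\|_{p_i}$. By the invariance of $m$ we have $\tilde m(\pi_VL_w^{-1}\xi)=m(\xi)$ on $\Gamma$, so $\int Tf=\Lambda_m(f_1,\dots,f_n)$.
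\end{proof}

\begin{proof}[Theorem \ref{main} implies Corollary \ref{simplex}]
The orthogonal complement of $V_0:=\{(\beta_i\cdot t)_i:t\in\R^d\}$ is non-degenerate of dimension $k=n-d$. If $k\ge1$, choose $c$ with $\sum c_i=k$ and $0<c_i<\min(\frac12,1-\frac1{p_i})$, and let $w$ be $c$-balanced for $V_0^\perp$. If $k=0$, take $c_i=0$ and $w_i=1$. Apply Theorem \ref{main} to $V=L_wV_0$ and the flows $x\mapsto x+(t/w_i)e_i$. This gives the claim with truncations to ellipsoids instead of balls. After a dilation of the coordinates, the difference is controlled by Lemma \ref{maximal}.
\end{proof}

It suffices to prove Theorem \ref{main} for the coordinate flows, by Calder\'on's transference argument \cite{Calderon}. Indeed, restrict the supremum to $R\le R_0$. For $\omega\in X$, apply the coordinate estimate to the functions
$$x\mapsto F_i(U_1^{x_1}\cdots U_n^{x_n}\omega)\one_{|x|\le\rho+R_0}.$$
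Raise the result to the power $p$, keep only the points $|x|\le\rho$, and integrate in $\omega$ using H\"older's inequality. This gives the estimate on $X$ with an extra factor $(1+R_0/\rho)^{n/p}$. Now let $\rho\to\infty$ and then $R_0\to\infty$.

\section{Discretization in the frequency space}

From now on the flows are the coordinate flows. We put $W:=V^\perp$ and $k:=\dim W$. When $k=0$, integration over $W$ is evaluation at a point. Constants may depend on $n$, $c$ and the $p_i$.

Choose $r_i>\max(2,p_i')$ and $c_i'>c_i$ with $c_i'r_i<1$. Next choose $\varepsilon>0$ small and then $q\ge2$ large, so that for all $i$
\begin{equation}\label{exponents}
(1-\varepsilon)p_i>r_i',\qquad(c_i'+2/q)\,r_i\le1-\varepsilon,\qquad 2/q<\varepsilon,\qquad q>p_i .
\end{equation}
Let $A$ and $\mathcal B$ be given by Lemma \ref{bases}. Fix a large integer $j_0$, on which no constant will depend.

A \emph{fibre} of $F_i$ is its restriction to a line in the direction $e_i$. We call $F_i$ \emph{elementary} if it is a finite sum of products of a $C_c^\infty$ function of $x_i$ and the characteristic function of a box in the other variables. Such a function has finitely many distinct fibres. We shall always make equal choices for equal fibres, so that everything constructed fibre by fibre is measurable. Given $x\in\R^n$, let $f_i$ be the fibre of $F_i$ through $x$, and put
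$$G_x(\eta):=\prod_{i=1}^n\hat f_i(\eta_i)e^{2\pi ix_i\eta_i},\qquad m_j(\eta):=(\hat K_j-\hat K_{j-1})(-\pi_V\eta).$$
Define
\begin{equation}\label{model}
\tilde T(F)(x):=\sup_{\theta\in\R^n}\ \sup_J\Big|\sum_{j\in J}\int m_j(\eta-\theta)G_x(\eta)\,d\eta\Big|,
\end{equation}
where $J$ runs over intervals of integers in $[-j_0,j_0]$. We shall prove that
\begin{equation}\label{restricted}
\|\tilde T(F)\|_p\le C\prod_{i=1}^n|E_i|^{1/p_i}\qquad\text{for elementary $F_i$ with }|F_i|\le\one_{E_i}.
\end{equation}

This implies Theorem \ref{main}. Restrict $\epsilon$ and $R$ in the definition of $T^*$ to $[2^{-j_0},2^{j_0}]$. By \eqref{cotlar} the resulting operator is at most $\tilde T+C\mathcal M$, so it too obeys \eqref{restricted}. By almost everywhere approximation and Fatou's lemma, it does so for all measurable $|F_i|\le\one_{E_i}$. We thus have restricted type estimates on an open set of tuples $(1/p_1,\dots,1/p_n)$. After the supremum is linearized, the multi-linear Marcinkiewicz theorem \cite{Janson,GLLZ} gives strong type on this set. Finally let $j_0\to\infty$.

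Let $\varrho$ be a smooth function of integral one supported in the unit ball of $W$, and put $\psi_j(\eta):=m_j(\eta)\varrho(2^{-j}\pi_W\eta)$. This is supported in $2^{j-1}\le|\eta|\le3\cdot2^j$. Since $m_j$ is invariant under $W$,
\begin{equation}\label{whitney}
m_j(\eta-\theta)=2^{-jk}\int_{\theta+W}\psi_j(\eta-\gamma)\,d\gamma .
\end{equation}
Fix an integer $b$ with $2^b\ge4(A+3)$, and define the \emph{tree symbols} $\sigma_j$ by
\begin{equation}\label{sigma}
\sigma_{j+b}(\eta):=2^{-jk}\int_{\gamma\in W,\ |\gamma|\le A2^j}\psi_j(\eta-\gamma)\,d\gamma .
\end{equation}
The functions $\sigma_j(2^j\cdot)$ are bounded in $C^N$ and supported in $2^{-b-1}\le|\eta|\le\frac14$.

We shall use the usual Fourier series expansion. A function $\sigma$ supported in $[-r,r]^n$, with $r=\frac14$ or $r=3$, can be written as
\begin{equation}\label{tensor}
\sigma=\sum_\nu\alpha_\nu\,\varphi_{\nu,1}\otimes\dots\otimes\varphi_{\nu,n},\qquad\sum_\nu|\alpha_\nu|\le C\|\sigma\|_{C^{12n}},
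\end{equation}
where each $\varphi_{\nu,i}$ is supported in $[-\frac43r,\frac43r]$ and has $C^{10}$ norm at most $1$.

\section{The geometry of tiles and trees}\label{tiles}

Here we work with one function $f\in C_c^\infty(\R)$ with $|f|\le1$. Write $f^\xi(y):=e^{-2\pi i\xi y}f(y)$. The dyadic interval of length $2^{-j}$ containing $x$ is $I_j(x)$, and the centre of $I$ is $x_I$.

A \emph{tile} is a pair $(I,\xi)$, where $\xi\in\R$ and $I$ is a dyadic interval with $2^{-j_0}\le|I|\le2^{j_0}$. Its \emph{size} is
$$\size(I,\xi):=\sup_{x\in I}\ \sup_\varphi|\varphi(|I|D)f^\xi(x)|,$$
where $\varphi$ runs over $C^1$ functions supported in $[-4,4]$ with $|\varphi'|\le1$. These symbols have uniformly integrable kernels, so sizes are bounded by an absolute constant $C_0$. Multiplying $\varphi$ by a linear phase shows that
\begin{equation}\label{growth}
|\varphi(|I|D)f^\xi(y)|\le C\la(y-x_I)/|I|\ra\size(I,\xi)\qquad(y\in\R).
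\end{equation}
The same device and an integration by parts show that, for \emph{every} $x\in I$,
\begin{equation}\label{osc}
\size(I,\xi)\le C\sup_{|u-\xi|,|v-\xi|\le4/|I|}\Big|\int_u^v\hat f(\eta)e^{2\pi ix\eta}\,d\eta\Big| .
\end{equation}

The \emph{tree} with top $T=(I_T,\xi_T)$ is the set of tiles $(I,\xi)$ with $I\subset I_T$ and $|\xi-\xi_T|\le8/|I|$. We select tops in stages $l=1,2,\dots$. At stage $l$, consider the tiles of size greater than $C_02^{-l}$ which lie in no tree selected so far. As long as there is such a tile, select one with $|I|$ maximal as a new top. Let $N_l(x)$ be the number of tops of stage $l$ with $x\in I_T$.

\begin{lemma}\label{count}
Each stage terminates, and $N_l\le C_r(2^l\V_rf)^r$ for every $r>2$.
\end{lemma}

\begin{proof}
Let $T$ be selected before $T'$ at stage $l$, with $x\in I_T\cap I_{T'}$. Then $I_{T'}\subset I_T$, and hence $|\xi_T-\xi_{T'}|>8/|I_{T'}|$. So the intervals $[\xi_T-4/|I_T|,\xi_T+4/|I_T|]$ belonging to the tops counted by $N_l(x)$ are pairwise disjoint. The bound follows from \eqref{osc}. It is integrable by Theorem \ref{varcar}, and every $I_T$ has length at least $2^{-j_0}$, so the stage is finite.
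\end{proof}

The \emph{level} $\ell(I,\xi)\in\{1,2,\dots,\infty\}$ is the first stage at which a tree containing $(I,\xi)$ is selected. By construction
\begin{equation}\label{level}
\size(I,\xi)\le2C_02^{-\ell(I,\xi)},\qquad\ell(I',\xi)\le\ell(I,\xi)\quad\text{if }I'\subset I .
\end{equation}
For a top $T$ of stage $l$, put
$$\I_T:=\{I\subset I_T:\ \ell(I,\xi_T)=l\}.$$
This family contains $I_T$. By \eqref{level}, it contains every dyadic interval lying between one of its members and $I_T$.

Finally we sort the tops of stage $l$ into \emph{layers}. The layer number $a(T)$ is the number of tops $T'$ of stage $l$, selected no later than $T$, with $I_{T'}\supset I_T$. The intervals $I_T$ in one layer are pairwise disjoint, and
\begin{equation}\label{layer}
a(T)\le N_l(x)\qquad(x\in I_T).
\end{equation}

\section{Tree estimates}

The tree estimate rests on two propositions. The first moves a whole layer to frequency zero.

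\begin{proposition}\label{proj}
For each layer $\mathbf T$ of stage $l$ there are functions $h$ and $\mu$ on $\R$ such that $|h|\le C\mu$, $\mu\ge1$ on $\bigcup_{T\in\mathbf T}I_T$, and
$$\|\mu\|_s^s\le C_s\sum_{T\in\mathbf T}|I_T|\qquad(1\le s<\infty),$$
with the following property. Let $T\in\mathbf T$ and $x\in I_T$, and let $j$ run over the interval of integers for which $I_j(x)\in\I_T$. Then there are numbers $v_j$ and $\delta_j\ge0$ with
\begin{equation}\label{bv}
\sup_j|v_j|+\sum_j|v_{j+1}-v_j|+\sum_j\delta_j\le C\mu(x),
\end{equation}
such that
\begin{equation}\label{approx}
|\varphi(2^{-j}D)(2^lf^{\xi_T}-h-v_j)(x)|\le\delta_j
\end{equation}
for every $\varphi$ supported in $[-\frac12,\frac12]$ with $\|\varphi\|_{C^{10}}\le1$.
\end{proposition}

The second is the estimate at frequency zero. Write $\|\cdot\|_{(q)}$ for the norm of $L^q+L^\infty$. A bound on $\|F\|_{(q)}$ gives $|\{|F|>t\}|\le Ct^{-q}$ for large $t$. Conversely, such a tail bound with exponent $q+1$ controls $\|F\|_{(q)}$. In particular
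\begin{equation}\label{algebra}
\|F_1\cdots F_r\|_{(q)}\le C\prod_i\|F_i\|_{(r(q+1))}.
\end{equation}
For non-empty $S\subset\{1,\dots,n\}$, let $\kappa_j^S$ be the inverse Fourier transform of the restriction of $\sigma_j$ to $\R^S$. Put
$$\Pi_j^S(h)(x):=\int_{\R^S}\kappa^S_j(t)\prod_{i\in S}h_i(x-t_ie_i)\,dt,\qquad\Pi^S_*(h):=\sup_J\Big|\sum_{j\in J}\Pi^S_j(h)\Big|,$$
where $J$ runs over intervals in $[-j_0,j_0]$.

\begin{proposition}\label{para}
For every $2\le q<\infty$ there is $s<\infty$ such that
$$\|\Pi_*^S(h)\|_{(q)}\le C_q\prod_{i\in S}\big(\|h_i\|_2+\|h_i\|_s\big).$$
The norms may be taken with respect to any positive multiple of Lebesgue measure on $\R^n$, with the same constant.
\end{proposition}

These are proved in Sections \ref{proj-sec} and \ref{para-sec}.

Now fix $F_i$ and $E_i$ as in \eqref{restricted}, and put $\Omega:=\max_i|E_i|$. Carry out the selection of Section \ref{tiles} on every fibre of every $F_i$. We write $N_{i,l}(x)$ and $\V_rF_i(x)$ for the quantities belonging to the fibre of $F_i$ through $x$. For $l=(l_1,\dots,l_n)$ let $|l|:=\sum l_i$.

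\begin{proposition}\label{tree}
For all $n$-tuples $l$ and $a$ of positive integers there is a function $\Theta_{l,a}\ge0$ on $\R^n$, with
\begin{equation}\label{theta}
\|\Theta_{l,a}\|_q^q\le C4^{|l|}\Omega,
\end{equation}
such that the following holds. Let $x\in\R^n$. For each $i$ let $T_i$ be a top of stage $l_i$ and layer $a_i$ for the fibre of $F_i$ through $x$, and put $\zeta:=(\xi_{T_1},\dots,\xi_{T_n})$. Let $J$ be an interval of integers such that $I_j(x_i)\in\I_{T_i}$ for all $j\in J$ and all $i$. Then
$$\Big|\sum_{j\in J}\int\sigma_j(\eta-\zeta)G_x(\eta)\,d\eta\Big|\le C2^{-|l|}\big(1+\Theta_{l,a}(x)\big).$$
\end{proposition}

\begin{proof}
Apply Proposition \ref{proj} to layer $a_i$ of stage $l_i$ on each fibre of $F_i$. This gives functions $h_i$ and $\mu_i$ on $\R^n$, which vanish on fibres where the layer is empty. By Lemma \ref{count}, and Theorem \ref{varcar} with $p=2$,
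\begin{equation}\label{hnorm}
\|h_i\|_s^s+\|\mu_i\|_s^s\le C_s|\{N_{i,l_i}\ge1\}|\le C_s4^{l_i}|E_i|\qquad(1\le s<\infty).
\end{equation}

Fix $x$, the $T_i$ and $J$. Put $g_i:=2^{l_i}f_i^{\xi_{T_i}}$, and let $\tilde h_i$ be the fibre of $h_i$ through $x$. The quantity to be estimated equals
$$2^{-|l|}\Big|\sum_{j\in J}\sigma_j(D)(g_1\otimes\dots\otimes g_n)(x)\Big| .$$
Let $v_{i,j}$ and $\delta_{i,j}$ be the numbers provided by Proposition \ref{proj}. For $\varphi$ as in \eqref{approx} and $j\in J$, we have $|\varphi(2^{-j}D)g_i(x_i)|\le C$ by \eqref{level}. Hence also $|\varphi(2^{-j}D)(\tilde h_i+v_{i,j})(x_i)|\le C\mu_i(x)$.

We replace $g_i$ by $\tilde h_i+v_{i,j}$, one index at a time. By \eqref{tensor} and \eqref{approx}, the error in the $j$-th term is at most $C\sum_i\delta_{i,j}\prod_{i'\ne i}\mu_{i'}(x)$. By \eqref{bv} these errors sum to at most $C\prod_i\mu_i(x)$. Since $\sigma_j(0)=0$, what remains is
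$$\sum_{S\ne\emptyset}\ \sum_{j\in J}\Big(\prod_{i\notin S}v_{i,j}\Big)\Pi_j^S(h)(x).$$
Summation by parts and \eqref{bv} bound the inner sum by $C\,\Pi_*^S(h)(x)\prod_{i\notin S}\mu_i(x)$. Altogether we obtain the bound $C2^{-|l|}\Xi(x)$, where
$$\Xi:=\Big(1+\sum_{S\neq\emptyset}\Pi^S_*(h)\Big)\prod_i(1+\mu_i).$$
With respect to the measure $dx/(4^{|l|}\Omega)$, we have $\|\Xi\|_{(q)}\le C$ by \eqref{hnorm}, Proposition \ref{para} and \eqref{algebra}. Thus $\Xi\le C+\Theta_{l,a}$ for a function $\Theta_{l,a}$ obeying \eqref{theta}.
\end{proof}

\section{Proof of Proposition \ref{proj}}\label{proj-sec}

For $T\in\mathbf T$ put $g_T:=2^lf^{\xi_T}$, and define $j_T$ by $|I_T|=2^{-j_T}$. By \eqref{growth} and \eqref{level},
\begin{equation}\label{pq}
|P_jg_T(y)|+|Q_jg_T(y)|\le C\la2^j(y-x_I)\ra\qquad(I\in\I_T,\ |I|=2^{-j}).
\end{equation}
Let $\chi$ be a Schwartz function of integral one with spectrum in $[-\frac18,\frac18]$. For $|I|=2^{-j}$ put $\chi_I:=\one_I*2^j\chi(2^j\cdot)$. The $\chi_I$ of a given scale sum to $1$. Define
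$$h_j:=\sum_{T:\,j_T<j}\ \sum_{I\in\I_T,\ |I|=2^{-j}}\chi_I\,Q_jg_T,\qquad h:=\sum_jh_j .$$
The spectrum of $h_j$ lies in $\frac38\,2^j\le|\tau|\le2^{j+2}$.

Call $I\in\I_T$ a \emph{boundary interval} if one of its two neighbours of the same length is not in $\I_T$. In particular $I_T$ is one. Summing over the boundary intervals of all $T\in\mathbf T$, put
$$\mu_j(x):=\sum_{I\text{ boundary},\ |I|=2^{-j}}\la2^j(x-x_I)\ra^{-2},\qquad\mu:=\sum_{T\in\mathbf T}\one_{I_T}+\sum_j\mu_j .$$

We first estimate $\mu$, by a variant of the boundary count in \cite{MTT2}. Suppose that $I\in\I_T$ and that its left neighbour $I^-$ is not in $\I_T$. Let $S_I$ be the left half of $I^-$ if $I^-\subset I_T$, and the right half of $I$ otherwise.

Sets of the second kind are pairwise disjoint, because the corresponding intervals $I$ share the left endpoint of $I_T$. Sets of the first kind are also pairwise disjoint. Indeed, if $S_{I'}$ meets $S_I$ and $|I'|<|I|$, then $I'\subset I^-$, which forces $I^-\in\I_T$.

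We argue symmetrically for right neighbours. In this way each boundary interval $I$ receives a set $S_I\subset I_T$ of measure $|I|/2$ within distance $|I|$ of $I$, and these sets have overlap at most $4$. Since $\sum_j\mu_j\le C\sum_I(M\one_{S_I})^2$, the Fefferman--Stein inequality in $L^{2s}(\ell^2)$ gives the required bound for $\|\mu\|_s$.

Say that an interval $I$ of length $2^{-j}$ is \emph{separated} from $x$ if, for some $T\in\mathbf T$, exactly one of $I$ and $I_j(x)$ lies in $\I_T$. There is then a boundary interval of length $2^{-j}$ between $I$ and $I_j(x)$, possibly equal to one of them. Considering the separated interval closest to $x$, we obtain
\begin{equation}\label{sep}
\sum_{I\text{ separated from }x,\ |I|=2^{-j}}\la2^j(y-x_I)\ra^{-3}\le C\mu_j(x)\la2^j(y-x)\ra^3\qquad(y\in\R).
\end{equation}
If $I_j(x)$ lies in no $\I_T$, then every interval occurring in $h_j$ is separated from $x$. In that case \eqref{pq} and \eqref{sep} give
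\begin{equation}\label{outside}
|h_j(x)|\le C\mu_j(x).
\end{equation}

Now fix $T\in\mathbf T$ and $x\in I_T$, and let $j(x)$ be the largest $j$ with $I_j(x)\in\I_T$. Put
$$b_j:=\begin{cases}-h_j&j<j_T,\\ P_jg_T-h_j&j=j_T,\\ Q_jg_T-h_j&j>j_T.\end{cases}$$
We claim that
\begin{equation}\label{bj}
|b_j(y)|+2^{-j}|b_j'(y)|\le C\mu_j(x)\la2^j(y-x)\ra^4\qquad(j\le j(x),\ y\in\R).
\end{equation}
Since $b_j$ has spectrum in $[-2^{j+2},2^{j+2}]$, it suffices to bound $b_j$ itself.

The terms of $h_j$ coming from tops $T'\ne T$ involve only intervals separated from $x$, because $x\notin I_{T'}$. They are controlled by \eqref{pq} and \eqref{sep}. This settles the case $j<j_T$. For $j=j_T$ there remains $P_jg_T$, which is acceptable by \eqref{pq} because $\mu_{j_T}(x)\ge\frac14$. For $j_T<j\le j(x)$ there remains
$$\sum_{I\notin\I_T,\ |I|=2^{-j}}\chi_I\,Q_jg_T .$$
Here $I_j(x)\in\I_T$, so all the intervals in this sum are separated from $x$. We apply \eqref{sep}, together with \eqref{pq} for the interval $I_j(x)$. This proves \eqref{bj}.

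For $j_T\le j\le j(x)$ define
$$v_j:=\sum_{j'\le j}b_{j'}(x)=P_jg_T(x)-\sum_{j'\le j}h_{j'}(x),\qquad\delta_j:=C\sum_{j'\le j}2^{j'-j}\mu_{j'}(x).$$
Then \eqref{bv} follows from \eqref{bj}. Taking $j=j(x)$, and using \eqref{pq} and \eqref{outside}, we get $|h(x)|\le C\mu(x)$. For $x$ outside all the $I_T$, this bound follows from \eqref{outside} alone.

Finally let $\varphi$ be as in \eqref{approx}. The operator $\varphi(2^{-j}D)$ annihilates $g_T-P_jg_T$, and it annihilates $h_{j'}$ for $j'>j$. Hence
$$\varphi(2^{-j}D)(g_T-h-v_j)(x)=\sum_{j'\le j}\varphi(2^{-j}D)\big(b_{j'}-b_{j'}(x)\big)(x).$$
The kernel of $\varphi(2^{-j}D)$ is at most $C2^j\la2^jy\ra^{-10}$. By the derivative bound in \eqref{bj}, the term with index $j'$ is at most $C2^{j'-j}\mu_{j'}(x)$. This proves \eqref{approx}. \qed

\section{Deducing Theorem \ref{main} from Proposition \ref{tree}}

We prove \eqref{restricted}. Fix $x$, $\theta$ and $J$ in \eqref{model}. The choices made below need not be measurable in $x$, since only the resulting bound will be integrated.

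For $\gamma\in\R^n$ and $j\in J$, let $\ell(\gamma,j)$ be the vector whose $i$-th entry is the level of the tile $(I_j(x_i),\gamma_i)$ for the fibre $f_i$. Each entry is non-increasing in $j$. By \eqref{tensor} and \eqref{level}, every $\sigma$ supported in $[-3,3]^n$ satisfies
\begin{equation}\label{single}
\Big|\int\sigma(2^{-j}(\eta-\gamma))G_x(\eta)\,d\eta\Big|\le C\|\sigma\|_{C^{12n}}2^{-|\ell(\gamma,j)|}.
\end{equation}
By \eqref{whitney}, the sum in \eqref{model} equals
\begin{equation}\label{total}
\sum_{j\in J}2^{-jk}\int_{\theta+W}u_j(\gamma)\,d\gamma,\qquad u_j(\gamma):=\int\psi_j(\eta-\gamma)G_x(\eta)\,d\eta .
\end{equation}
This converges absolutely because $G_x$ is a Schwartz function, and $|u_j(\gamma)|\le C2^{-|\ell(\gamma,j)|}$ by \eqref{single}.

We run a second selection, in the set $(\theta+W)\times J$. The \emph{cone} with apex $(\xi,j_1)$ is
$$\{(\gamma,j):\ j\ge j_1,\ |\gamma-\xi|\le A2^j\}.$$
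At stage $L=n,n+1,\dots$, consider the points $(\xi,j)$ with $|\ell(\xi,j)|\le L$ which lie in no cone selected so far. As long as there is such a point, select one with $j$ minimal as a new apex.

For each selected apex $(\xi,j_1)$, with $l=\ell(\xi,j_1)$, choose for every $i$ a top $T_i$ of stage $l_i$ for $f_i$ whose tree contains $(I_{j_1}(x_i),\xi_i)$. Thus
\begin{equation}\label{near}
I_{j_1}(x_i)\subset I_{T_i},\qquad|\xi_i-\xi_{T_i}|\le8\cdot2^{j_1}.
\end{equation}

\begin{lemma}\label{apexes}
Each stage terminates, and the apexes of stage $L$ have $|\ell|=L$. The number of apexes with $\ell=l$ is at most $\prod_iN_{i,l_i}(x)^{c_i'}$.
\end{lemma}

\begin{proof}
By induction we may assume that the earlier stages have terminated. They cover all points with $|\ell|<L$, so the apexes of stage $L$ have $|\ell|=L$.

Fix $l$ with $|l|=L$. If some $N_{i,l_i}(x)$ vanishes, there is no apex with $\ell=l$. Otherwise let $B\in\mathcal B$. Suppose that two apexes $(\xi,j_1)$ and $(\xi',j_1')$ with $\ell=l$, selected in this order, have the same tops $T_i$ for all $i\in B$. Then $j_1\le j_1'$, and \eqref{near} gives $|\xi_i-\xi_i'|\le16\cdot2^{j_1'}$ for $i\in B$. Since $\xi-\xi'\in W$, it follows from \eqref{graph} that $|\xi-\xi'|\le A2^{j_1'}$. So the second apex lies in the first cone, which is impossible.

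Hence there are at most $\prod_{i\in B}N_{i,l_i}(x)$ such apexes, and we conclude by \eqref{mean}.
\end{proof}

The selected cones cover the set where $u_j(\gamma)\ne0$. For each cone let $\mathcal R$ be the part of it not covered by earlier cones. These regions are disjoint, and we split \eqref{total} accordingly.

\begin{lemma}\label{region}
Let $\mathcal R$ belong to an apex $(\xi,j_1)$ with $\ell(\xi,j_1)=l$, and let $a_i$ be the layer number of $T_i$. Then $\mathcal R$ contributes at most $C2^{-|l|}(1+\Theta_{l,a}(x))$ to \eqref{total}.
\end{lemma}

\begin{proof}
On $\mathcal R$ we have $|\ell|\ge|l|$, and hence $|u_j|\le C2^{-|l|}$. In particular each single scale contributes $O(2^{-|l|})$.

Let $j_2$ be the first scale at which our cone meets an earlier cone, with $j_2:=\max J+1$ if there is none. If that earlier cone has axis $\xi'$, then $|\xi-\xi'|\le2A2^{j_2}$. For $j\ge j_2$, the slice of $\mathcal R$ at scale $j$ lies in the difference of the balls of radius $A2^j$ about $\xi$ and $\xi'$. This difference has measure at most $C2^{j_2-j}2^{jk}$. So the scales $j\ge j_2$ together contribute $O(2^{-|l|})$.

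For $j_1\le j<j_2$ the slice of $\mathcal R$ is the whole ball about $\xi$. Discarding at most $b+1$ of these scales and recalling \eqref{sigma}, we are left with
\begin{equation}\label{core}
\sum_{j_1+b\le j\le j_2-2}\int\sigma_j(\eta-\xi)G_x(\eta)\,d\eta .
\end{equation}
For $j_1\le j<j_2$ the point $(\xi,j)$ lies in $\mathcal R$, so $|\ell(\xi,j)|\ge|l|$. By monotonicity it follows that
\begin{equation}\label{constant}
\ell(\xi,j)=l\qquad(j_1\le j<j_2).
\end{equation}

We claim that $I_j(x_i)\in\I_{T_i}$ for $j_1\le j\le j_2-2$. If not, the tile $(I_j(x_i),\xi_{T_i})$ lies in the tree of a top $T'$ of stage less than $l_i$. By \eqref{near},
$$|\xi_i-\xi_{T'}|\le8\cdot2^{j_1}+8\cdot2^j\le8\cdot2^{j+1}.$$
So $(I_{j+1}(x_i),\xi_i)$ lies in the same tree, contradicting \eqref{constant}.

Put $\zeta:=(\xi_{T_1},\dots,\xi_{T_n})$. By \eqref{near}, for $j\ge j_1+b$ we can write
$$\sigma_j(\eta-\xi)-\sigma_j(\eta-\zeta)=\sigma(2^{-j}(\eta-\xi)),$$
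where $\sigma$ is supported in $[-1,1]^n$ and has $C^{12n}$ norm $O(2^{j_1-j})$. By \eqref{single} and \eqref{constant}, we may therefore replace $\xi$ by $\zeta$ in \eqref{core} at a total cost of $O(2^{-|l|})$. Proposition \ref{tree} now applies.
\end{proof}

It remains to sum. Define
$$\Theta_l:=\Big(\sum_a\Theta_{l,a}^q\prod_ia_i^{-2}\Big)^{1/q},\qquad\Theta:=\sum_l2^{-\varepsilon|l|}\Theta_l .$$
By \eqref{theta} we have $\|\Theta_l\|_q\le C2^{2|l|/q}\Omega^{1/q}$. Since $2/q<\varepsilon$, this gives $\|\Theta\|_q\le C\Omega^{1/q}$.

By \eqref{layer}, the layer numbers in Lemma \ref{region} satisfy $a_i\le N_{i,l_i}(x)$. Therefore $\Theta_{l,a}(x)\le\Theta_l(x)\prod_iN_{i,l_i}(x)^{2/q}$. Lemmas \ref{apexes} and \ref{region} give a bound independent of $\theta$ and $J$, namely
$$\tilde T(F)\le C\sum_l2^{-|l|}(1+\Theta_l)\prod_iN_{i,l_i}^{c_i'+2/q}.$$
The $N_{i,l_i}$ are integers. So \eqref{exponents} and Lemma \ref{count} yield
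$$N_{i,l_i}^{c_i'+2/q}\le N_{i,l_i}^{(1-\varepsilon)/r_i}\le C(2^{l_i}\V_{r_i}F_i)^{1-\varepsilon}.$$
We arrive at the pointwise estimate
\begin{equation}\label{pointwise}
\tilde T(F)\le C(1+\Theta)\prod_{i=1}^n(\V_{r_i}F_i)^{1-\varepsilon}.
\end{equation}

By Theorem \ref{varcar} and \eqref{exponents}, $\|(\V_{r_i}F_i)^{1-\varepsilon}\|_s\le C_s|E_i|^{1/s}$ for $p_i\le s<\infty$. For the term $1$ in \eqref{pointwise}, apply H\"older's inequality with the exponents $p_i$. For the term $\Theta$, choose $i$ with $|E_i|=\Omega$. Place $\Theta$ in $L^q$, the $i$-th factor in $L^s$ with $\frac1s=\frac1{p_i}-\frac1q$, and each other factor in its $L^{p_{i'}}$. Both terms are at most $C\prod|E_i|^{1/p_i}$. This proves \eqref{restricted}, and with it Theorem \ref{main}, subject to Proposition \ref{para}.

\section{Proof of Proposition \ref{para}}\label{para-sec}

In this section $\R^n$ carries a fixed multiple of Lebesgue measure, and $|G|$ is the measure of a set $G$. Let $\mathbb E^i_j$ be the conditional expectation on dyadic intervals of length $2^{-j}$ in the variable $x_i$, and put $\Delta_j^i:=\mathbb E^i_{j+1}-\mathbb E^i_j$. We single out an index $i_0\in S$ and omit it from the notation $\mathbb E_j$, $\Delta_j$. The letter $i$ will run over $S\setminus\{i_0\}$.

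We first treat a dyadic model.

\begin{lemma}\label{dyadic}
For every $q<\infty$ there are $s$ and $t_0$, depending only on $n$ and $q$, with the following property. Let $Y$ and the $X^i$ be real functions of norm at most $1$ in both $L^2$ and $L^s$. Put $X^i_j:=\mathbb E^i_jX^i$, $Z_j:=\prod_iX_j^i$, and
$$\mathcal A:=\sup_{J\subset[-j_0,j_0]}\Big|\sum_{j\in J}Z_j\,\Delta_jY\Big|,$$
the supremum being over intervals. Then $|\{\mathcal A>t\}|\le t^{-q}$ for $t\ge t_0$.
\end{lemma}

\begin{proof}
The martingales will be considered for $-j_0\le j\le j_0+1$.

\emph{Step 1: stopping times.} For each integer $u\ge0$ define a step approximation $X^{i,u}$ of $X^i$ as follows. Start with $X^{i,u}_{-j_0}:=X^i_{-j_0}$. Put $X^{i,u}_j:=X^i_j$ if $|X^i_j-X^{i,u}_{j-1}|>2^{-u}$, and $X^{i,u}_j:=X^{i,u}_{j-1}$ otherwise. The remainder $R^{i,u}_j:=X^i_j-X^{i,u}_j$ satisfies $\mathbb E^i_jR^{i,u}_j=R^{i,u}_j$ and $|R^{i,u}_j|\le2^{-u}$.

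The jumps of $X^{i,u}$ are increments of the martingale $X^i_j$ between successive stopping times. So by the inequalities of Burkholder and Doob, the function
$$\Psi:=\Big(\sum_j|\Delta_jY|^2\Big)^{1/2}+\sum_i\Big[\sup_j|X^i_j|+\sum_{u\ge0}\la u\ra^{-2}\Big(\sum_j|X^{i,u}_{j+1}-X^{i,u}_j|^2\Big)^{1/2}\Big]$$
has $\|\Psi\|_s\le C_s$. Put $\delta:=t^{-q}/2$, $\lambda:=\delta^{-\eta}$ and $s:=2+2/\eta$, where $\eta>0$ will be chosen at the end. For large $t$,
\begin{equation}\label{psi}
\int_{\Psi>\lambda}\Psi^2\le C_s\lambda^{2-s}\le\delta .
\end{equation}
Suppose that the conclusion fails. Then there is a set $G\subset\{\mathcal A>t,\ \Psi\le\lambda\}$ with $|G|=\delta$. At each point of $G$,
\begin{equation}\label{jumps}
\begin{gathered}
|X^i_j|\le\lambda,\qquad X^{i,u}\text{ has at most $\lambda^2\la u\ra^44^u$ jumps},\\
\sum_j|X^{i,u}_{j+1}-X^{i,u}_j|\le\lambda^2\la u\ra^42^u .
\end{gathered}
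\end{equation}

\emph{Step 2: duality.} For $x\in G$ choose an interval $J(x)$ attaining the supremum, and let $\omega(x)$ be the sign of the corresponding sum. Put $w_j:=\max_{-j_0\le j'\le j}\mathbb E_{j'}\one_G$. Let $\beta$ run over the numbers $\delta,2\delta,4\delta,\dots$ below $2$. Let $\chi^\beta_j$ be the characteristic function of $\{\beta/2<w_j\le\beta\}$ if $\beta>\delta$, and of $\{w_j\le\delta\}$ if $\beta=\delta$. Define
$$H_j^\beta:=\omega\,\one_G\,\one_{j\in J}\,\chi_j^\beta .$$
At each point of $G$ this sequence is a sign times the characteristic function of an interval of $j$. Moreover
\begin{equation}\label{density}
\mathbb E_{j+1}|H^\beta_j|\le2\,\mathbb E_j|H^\beta_j|\le2\beta .
\end{equation}
For a sequence $B=(B_j)$ of bounded real functions, supported in $G$ and vanishing for $|j|>j_0$, write
$$[B]:=\Big(\sum_j\|\Delta_jB_j\|_2^2\Big)^{1/2},\qquad\Var B:=\sum_{j\in\Z}\|B_{j+1}-B_j\|_1 .$$
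The function $\chi^\beta_j\Delta_jY$ lies in the range of $\Delta_j$. Hence, by Cauchy--Schwarz,
$$t\delta\le\sum_\beta\sum_j\int H^\beta_jZ_j\,\Delta_jY\le\sum_\beta\,[H^\beta Z]\Big(\sum_j\int\chi_j^\beta|\Delta_jY|^2\Big)^{1/2}.$$
The last sum over $j$ is at most $C\lambda^2\delta/\beta$. For $\beta=\delta$ this holds because $\|Y\|_2\le1$. For $\beta>\delta$ it follows from \eqref{psi} and the weak type bound $|\{w_{j_0}>\beta/2\}|\le2\delta/\beta$. We shall prove that
\begin{equation}\label{goal}
[H^\beta Z]\le C(\lambda\log(1/\delta))^C(\beta\delta)^{1/2},
\end{equation}
with $C$ depending only on $n$. It follows that $t\le C'(\lambda\log(1/\delta))^{C'}$ with $C'=C'(n)$. Taking $\eta:=1/(2C'q)$, we reach a contradiction for large $t$. From now on we fix $\beta$ and write $H=H^\beta$.

\emph{Step 3: two energy inequalities.} Since $\|\Delta_jB_j\|_2^2=\|\mathbb E_{j+1}B_j\|_2^2-\|\mathbb E_jB_j\|_2^2$, a shift of the index gives
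\begin{equation}\label{energy}
[B]^2=\sum_j\big(\|\mathbb E_{j+1}B_j\|_2^2-\|\mathbb E_{j+1}B_{j+1}\|_2^2\big)\le2\sum_j\int(\mathbb E_{j+1}B_j)(B_j-B_{j+1}).
\end{equation}
Suppose that $|B_j|\le a|H_j|$ for a constant $a$. By \eqref{density} and \eqref{energy},
\begin{equation}\label{first}
[B]^2\le4a\beta\Var B .
\end{equation}
We claim that also
\begin{equation}\label{second}
[BR^{i,u}]^2\le4a\beta2^{-u}\big(2^{-u}\Var B+a\lambda^2\la u\ra^42^u\delta\big)+4\cdot2^{-u}(a^3\Var B)^{1/2}.
\end{equation}
Write $R=R^{i,u}$, and apply \eqref{energy} to $BR$, using
$$B_jR_j-B_{j+1}R_{j+1}=(B_j-B_{j+1})R_{j+1}+B_j(X^{i,u}_{j+1}-X^{i,u}_j)-B_j\Delta^i_jX^i .$$
Since $|\mathbb E_{j+1}(B_jR_j)|\le2a\beta2^{-u}$, the first two terms give the first part of \eqref{second}, by \eqref{jumps}. It remains to show that
\begin{equation}\label{twisted}
\Big|\sum_j\int\mathbb E_{j+1}(B_jR_j)\,B_j\,\Delta^i_jX^i\Big|\le2^{-u}(4a^3\Var B)^{1/2}.
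\end{equation}
For this we use the telescoping argument of Kova\v c \cite{Kovac}.

Denote the variables $x_i$ and $x_{i_0}$ by $y$ and $z$, and freeze the others. Consider a dyadic rectangle $I\times I'$ in $(y,z)$ with sides $2^{-j}$ and $2^{-j-1}$. On it, $R_j$ depends only on $z$, and $\Delta^i_jX^i=r(y)\alpha(z)$, where $r=\pm1$ on the two halves of $I$. The average of the integrand in \eqref{twisted} over this rectangle is
$$\avg_{z,z'\in I'}R_j(z')\,\alpha(z)\avg_{y\in I}r(y)B_j(y,z)B_j(y,z').$$
Let $d_j$ be the function which, on each such rectangle, satisfies
$$d_j^2=\avg_{z,z'\in I'}\Big(\avg_{y\in I}r(y)B_j(y,z)B_j(y,z')\Big)^2 .$$
By Cauchy--Schwarz and $\|X^i\|_2\le1$, the left side of \eqref{twisted} is at most $2^{-u}(\sum_j\int d_j^2)^{1/2}$.

For a single function $F$, let $\Box_{j,j'}(F)$ be the integral over $\R^n$ of the function which, on each dyadic rectangle $I\times I'$ with sides $2^{-j}$ and $2^{-j'}$, equals
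$$\avg_{z,z'\in I'}\Big(\avg_{y\in I}F(y,z)F(y,z')\Big)^2=\avg_{y,y'\in I}\Big(\avg_{z\in I'}F(y,z)F(y',z)\Big)^2 .$$
The first expression shows that $\Box_{j+1,j+1}(B_j)-\Box_{j,j+1}(B_j)=\int d_j^2$. The second shows that $\Box_{j,j+1}\ge\Box_{j,j}$. Therefore
\begin{align*}
\sum_j\int d_j^2&\le\sum_j\big(\Box_{j+1,j+1}(B_j)-\Box_{j,j}(B_j)\big)\\
&=\sum_j\big(\Box_{j+1,j+1}(B_j)-\Box_{j+1,j+1}(B_{j+1})\big)\le4a^3\Var B .
\end{align*}
This proves \eqref{twisted} and \eqref{second}.

\emph{Step 4: expansion of the product.} We suppress the index $j$, and put
\begin{gather*}
Z^u:=\prod_iX^{i,u},\qquad Z^{u,i}:=\prod_{i'\ne i}X^{i',u},\\
D^u:=Z^{u+1}-Z^u-\sum_iZ^{u,i}(X^{i,u+1}-X^{i,u}).
\end{gather*}
Let $u_0$ be the least integer with $2^{u_0}\ge\delta^{-3}$. We approximate $Z$ by $Z^u$ for $u\le u_0$. For $u\ge u_0$ we use the corrected approximation $Z^u+\sum_iZ^{u,i}R^{i,u}$, as in rough path theory \cite{Lyons}. Telescoping gives, with uniform convergence on $G$,
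\begin{align*}
Z=Z^0&+\sum_{u<u_0}(Z^{u+1}-Z^u)+\sum_iZ^{u_0,i}R^{i,u_0}\\
&+\sum_{u\ge u_0}\Big(D^u+\sum_i(Z^{u+1,i}-Z^{u,i})R^{i,u+1}\Big).
\end{align*}
We multiply by $H$ and estimate each term by \eqref{first} or \eqref{second}. The entries of the following table are upper bounds, up to factors $C(\lambda\la u\ra)^C$, with $u=0$ in the first row and $u=u_0$ in the fourth.
$$\begin{array}{l|c|c|c|l}
B&\text{extra factor}&a&\Var B&[\text{term}]^2\\ \hline
HZ^0&1&1&\delta&\beta\delta\\
H(Z^{u+1}-Z^u)&1&2^{-u}&2^u\delta&\beta\delta\\
HD^u&1&4^{-u}&\delta&4^{-u}\beta\delta\\
HZ^{u_0,i}&R^{i,u_0}&1&2^{u_0}\delta&\beta\delta+2^{-u_0/2}\delta^{1/2}\\
H(Z^{u+1,i}-Z^{u,i})&R^{i,u+1}&2^{-u}&2^u\delta&4^{-u}(\beta\delta+\delta^{1/2})
\end{array}$$
The values of $a$ come from $|X^{i,u+1}-X^{i,u}|\le2^{1-u}$ and Taylor's formula. In the fourth row, $\Var B$ is estimated by the total variation bound in \eqref{jumps}. In the other rows it is estimated by $a\delta$ times the number of jumps.

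Since $\beta\ge\delta$, we have $2^{-u_0/2}\delta^{1/2}\le\beta\delta$, and $4^{-u}\delta^{1/2}\le2^{-u}\beta\delta$ for $u\ge u_0$. The terms with $u\ge u_0$ therefore decay geometrically, and there are $O(\log(1/\delta))$ other terms. The triangle inequality for $[\,\cdot\,]$ gives \eqref{goal}.
\end{proof}

To pass to smooth symbols we use two standard square function estimates in one variable; compare \cite{JSW}. Let $\varphi$ and $\psi$ be supported in $[-2,2]$ with $C^{10}$ norm at most $1$, and let $\psi$ vanish on a fixed neighbourhood of the origin. Then for $1<s<\infty$ and $z\in\Z$,
\begin{align}
\Big\|\Big(\sum_j|\Delta_{j+z}\psi(2^{-j}D)h|^2\Big)^{1/2}\Big\|_s&\le C2^{-\epsilon_s|z|}\|h\|_s,\label{sq1}\\
\Big\|\Big(\sum_j|\varphi(2^{-j}D)h-\varphi(0)\mathbb E_jh|^2\Big)^{1/2}\Big\|_s&\le C\|h\|_s,\label{sq2}
\end{align}
with $\epsilon_s>0$. For $s=2$, \eqref{sq1} follows from $\|\Delta_{j+z}\psi(2^{-j}D)\|_{2\to2}\le C2^{-|z|/2}$. It holds without decay for every $s$, by the Fefferman--Stein and Littlewood--Paley inequalities, and one interpolates. Littlewood--Paley theory reduces \eqref{sq2} to the case $\varphi=\phi$. That case follows from \eqref{sq1} and the identity
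$$P_j-\mathbb E_j=\sum_{j'\le j\le j''}\Delta_{j''}Q_{j'}-\sum_{j''<j<j'}\Delta_{j''}Q_{j'} .$$

The restriction of $\sigma_j$ to $\R^S$ is supported where $|\eta|\sim2^j$. By a partition of unity we may assume that it is supported where $|\eta_{i_0}|\sim2^j$, for some $i_0\in S$. A Fourier series expansion as in \eqref{tensor} then reduces Proposition \ref{para} to the sums
$$\sum_{j\in J}\alpha_j\,\psi(2^{-j}D_{i_0})h_{i_0}\prod_i\varphi_i(2^{-j}D_i)h_i .$$
Here $|\alpha_j|\le1$, the symbols are as in \eqref{sq1} and \eqref{sq2}, and $D_i$ acts in the variable $x_i$.

Replace each $\varphi_i(2^{-j}D_i)h_i$ by $\varphi_i(0)\mathbb E_j^ih_i$. Uniformly in $J$, the error is dominated by a sum of products of two square functions and some maximal functions. By \eqref{sq2} and H\"older's inequality, its $L^q$ norm is at most a constant times the product of the $L^{|S|q}$ norms of the functions. This is acceptable if $s\ge nq$.

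Finally, write
$$\alpha_j\psi(2^{-j}D_{i_0})h_{i_0}=\sum_{z\in\Z}\Delta_{j+z}Y^z,\qquad Y^z:=\sum_{|j|\le j_0}\alpha_j\Delta_{j+z}\psi(2^{-j}D_{i_0})h_{i_0}.$$
By \eqref{sq1} and Burkholder's inequality, the $L^2$ and $L^s$ norms of $Y^z$ are at most $C2^{-\epsilon|z|}$ times those of $h_{i_0}$, for some $\epsilon>0$. A dilation of $x_{i_0}$ by $2^z$ turns $\Delta_{j+z}$ into $\Delta_j$. It leaves the $\mathbb E^i_j$ unchanged and multiplies the measure by a constant. So Lemma \ref{dyadic}, applied with exponent $q+1$ to real and imaginary parts, gives
$$\Big\|\sup_J\Big|\sum_{j\in J}\Delta_{j+z}Y^z\prod_i\mathbb E^i_jh_i\Big|\,\Big\|_{(q)}\le C2^{-\epsilon|z|}\prod_{i'\in S}\big(\|h_{i'}\|_2+\|h_{i'}\|_s\big).$$
Summing in $z$ completes the proof of Proposition \ref{para}. \qed

\section{Proof of Proposition \ref{counter}}

Choose a non-degenerate $k$-dimensional subspace $W_0$ of $\{\eta_2+\dots+\eta_n=0\}$. Since $k\ge2$, it contains a vector $v$ with $v_1=0$ and $v_i\ne0$ for all $i\ge2$. For small $\epsilon>0$ put
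$$W_\epsilon:=\{\eta-\epsilon\eta_1e_2:\eta\in W_0\},\qquad w^\epsilon:=(\epsilon,1,\dots,1),\qquad\Gamma':=L_{w^\epsilon}W_\epsilon .$$
Then $\Gamma'$ is a non-degenerate subspace of $\Gamma$, and $v\in W_\epsilon$. Since $W_\epsilon\to W_0$, Lemma \ref{weights} shows that the $c$-balanced weight of $\Gamma'$ is comparable to $w^\epsilon$, uniformly in $\epsilon$.

Since $e_1\notin W_0$, there is $0<\kappa<\frac12$ such that the cube $e_1+[-\kappa,\kappa]^n$ has distance at least $\kappa$ from $W_\epsilon$ for all small $\epsilon$. Put $\varphi(\tau):=\phi(2\tau/\kappa)$. Given large integers $J$ and $S$, a small $\epsilon\le1/S$, and a sufficiently large $\Lambda$, define
$$m(\xi):=\sum_{j=1}^J\sum_{s=1}^Se^{-2\pi i4^js/S}\,\varphi(4^{-j}\xi_1-1)\prod_{i=2}^n\varphi\big(\epsilon4^{-j}(\xi_i-\Lambda sv_i)\big).$$
The summands have disjoint supports. In the variables $L_{w^\epsilon}^{-1}\xi$, each is a bump function at scale $4^j/\epsilon$, at distance comparable to $4^j/\epsilon$ from $W_\epsilon$. Hence the restriction of $m$ to $\Gamma$ obeys \eqref{symbol}, up to a constant independent of $J$, $S$, $\epsilon$ and $\Lambda$.

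Let $\chi\ge0$ be a non-zero Schwartz function with spectrum in $[-\kappa,\kappa]$, and take
$$f_1(x):=\chi(x)\sum_{j=1}^Je^{2\pi i4^jx},\qquad f_i(x):=\sum_{s=1}^S\chi(Sx-s)e^{2\pi i\Lambda sv_ix}\quad(i\ge2).$$
Then $\|f_i\|_{p_i}\le C$ for $i\ge2$, and $\|f_1\|_{p_1}\le CJ^{1/2}$ by the classical estimate for lacunary series. Each summand of $m$ picks out exactly one term of each function. Since $\sum_iv_i=0$,
$$\Lambda_m(f_1,\dots,f_n)=\sum_{j=1}^J\sum_{s=1}^S\int\chi(x)\,e^{2\pi i4^j(x-s/S)}\,\chi(Sx-s)^{n-1}\,dx .$$
As $S\to\infty$ this tends to $J\int_0^1\chi\int_\R\chi^{n-1}$, a positive multiple of $J$. The constant in \eqref{form} is therefore at least a fixed positive multiple of $J^{1/2}$, and $J$ is arbitrary. \qed

\end{document}
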